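# Unique tangent maps for generic target metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** White showed that a harmonic map into a smooth manifold can have many tangent maps at an isolated singularity, and asked whether this can happen for generic metrics on the target. We prove that for generic metrics a tangent map that is smooth away from the origin is unique. For minimizing maps, uniqueness then holds at every point in dimension 3, and off a set of codimension 4 in higher dimensions. The reason is that generic smooth metrics satisfy the Łojasiewicz–Simon inequality at all harmonic maps, however degenerate.

---

Let $N$ be a compact smooth manifold without boundary, let $g$ be a smooth riemannian metric on $N$, and let $\Omega$ be an open subset of $R^m$, $m\ge3$. After embedding $(N,g)$ isometrically in a euclidean space, we can speak of $W^{1,2}$ maps $f:\Omega\to N$ and of their energy
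$$E(f)=\int|Df|^2 .$$
Such a map is *minimizing* if no compactly supported change lowers its energy. It is *stationary* if it solves the Euler–Lagrange equations weakly and is also critical for compactly supported deformations of the domain. Minimizing maps are stationary, and their singular sets have Hausdorff dimension at most $m-3$ [SU].

To study $f$ near a point $x$, one forms the maps
$$f_{x,r}(y)=f(x+ry).$$
A weak limit of these along a sequence $r_i\to0$ is a *tangent map* at $x$. Tangent maps are homogeneous of degree zero. We call one *regular* if it is smooth away from the origin. If $f$ is minimizing, then the convergence is strong and the limit is minimizing [Lu], so for $m=3$ all tangent maps are regular. The difficulty is that the limit might depend on the sequence.

Simon [S1] proved that a regular tangent map is unique if $g$ is real analytic. His study of the top stratum of the singular set [S2] also uses analyticity. For smooth metrics, Gulliver and White [GW] proved uniqueness when $m=3$ and $N$ is a surface. Naber and Valtorta [NV] proved that the plane of symmetry of the tangent maps is unique almost everywhere on each stratum.

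On the other hand, White [W1] found a smooth target for which minimizing maps of $B^4$ have a continuum of regular tangent maps, for an open set of boundary values. He also gave a harmonic example on $B^3$, and Hirsch [H] has given minimizing $p$-harmonic examples. So perturbing the boundary values does not restore uniqueness, although for analytic targets it does restrict the singularities [Li]. White asked whether perturbing the metric on $N$ does [W1, Question 2].

We show that the answer is yes for the kind of singularity considered by Simon and White. Spaces of metrics carry the $C^\infty$ topology, and a set is *residual* if its complement is meagre.

**Theorem 1.** *There is a residual set $\mathcal G$ of smooth metrics on $N$ such that the following hold for every $g\in\mathcal G$, every $m\ge3$, and every minimizing map $f:\Omega\to(N,g)$.*

1. *If $f$ has a regular tangent map at $x$, then it has no other tangent map at $x$. In particular, if $m=3$, then the tangent map is unique at every point.*
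2. *If $m\ge4$, then the points at which $f$ has more than one tangent map form a set of Hausdorff dimension at most $m-4$.*

*Assertion 1 also holds for finite energy maps that are merely stationary in $\Omega\setminus\{x\}$, provided the regular tangent map is a strong $W^{1,2}_{\rm loc}$ limit.*

*The complement of $\mathcal G$ has infinite codimension: if $T$ is any closed manifold, then for a residual set of smooth families $(g_t)_{t\in T}$, every $g_t$ belongs to $\mathcal G$.*

Theorem 1 does not settle uniqueness on the exceptional set in assertion 2. As far as we know, that problem is open for analytic metrics too.

The usual way to prove a generic statement is to show that all critical points are nondegenerate, as in the bumpy metric theorems [W2, M]. That is impossible here. Even the Morse–Bott property fails for an open set of metrics (see the Remarks). We prove instead that the inequality behind Simon's theorem is itself generic.

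Let $M$ be a closed riemannian manifold, and let $\tau(\psi)$ denote the tension field of $\psi:M\to(N,g)$. We say that $g$ has *property* (Ł) *on* $M$ if for each smooth harmonic map $\varphi:M\to(N,g)$ there are $\alpha\in(0,1)$ and $C$ such that
$$|E(\psi)-E(\varphi)|\le C\,\|\tau(\psi)\|_{L^2}^{1+\alpha}\tag{Ł}$$
for all $\psi$ in a $C^{2,1/2}$ neighborhood of $\varphi$. Analytic metrics have this property [S1].

**Theorem 2.** *Let $M$ be a closed riemannian manifold and $T$ a closed manifold, possibly a point. For a residual set of smooth families $(g_t)_{t\in T}$ of metrics on $N$, every $g_t$ has property* (Ł) *on $M$.*

The set $\mathcal G$ will consist of the metrics that have property (Ł) on all the round spheres $S^{n-1}$, $n\ge3$.

Theorem 2 comes from a general fact about families of functions. Let $P$ be a second countable Baire space, and let $A$ be a dense subset of $P$. Call a function $F$ on an open subset of $P\times R^n$ *admissible* if

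- $F$ and all its partial derivatives in the euclidean variables exist and are jointly continuous, and
- $F(p,\cdot)$ is real analytic whenever $p\in A$.

**Theorem 3.** *Let $F(p,t,x)$ be admissible on an open set $W\subset P\times R^l\times R^n$. For all $p$ outside a meagre set, the following holds. If $(p,t_0,x_0)\in W$ and $h=F(p,t_0,\cdot)$, then there are $\alpha\in(0,1)$ and $C$ such that*
$$|h(x)-h(x_0)|\le C|\nabla h(x)|^{1+\alpha}\qquad\text{for all $x$ near $x_0$.}\tag{1}$$

The closest earlier result we know is Le Gal's theorem [LG], also announced by Grigoriev, that a generic smooth function generates an o-minimal structure. Like Le Gal, we proceed by way of quasianalyticity. His proof uses a transcendence condition on the Taylor coefficients of a function that can be varied freely. Our functions depend on the metric through an elliptic equation and cannot be varied freely. Theorem 3 therefore assumes no transversality, and not even differentiability in $p$.

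We prove the theorems in reverse order.

**Proof of Theorem 3.** A smooth function is *flat* at a point if its Taylor series there is zero.

Note that the implicit function theorem holds for admissible functions. The contraction mapping theorem gives a solution that is continuous in all variables. The usual formulas show that its derivatives are continuous, and for $p\in A$ it is analytic.

**Lemma 1.** *Let $\mathcal H$ be a countable set of admissible functions on an open set $W\subset P\times R^n$. There is a meagre set $B\subset P$ with the following property. If $p\notin B$ and $(p,w)$ is a common zero of $\mathcal H$, then there is a continuous map $q\mapsto w(q)$, defined near $p$, such that $w(p)=w$ and each $(q,w(q))$ is a common zero of $\mathcal H$.*

*Proof.* We use induction on $n$. By second countability we may assume that $W=U\times V$, where $V$ is an open ball (a point if $n=0$). The sets
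$$Z_h=\{p\in U:h(p,\cdot)\equiv0\},\qquad Z=\bigcap_{h\in\mathcal H}Z_h$$
are closed in $U$. Put the boundary of $Z$ in $U$, which is nowhere dense, into $B$. If $p\in Z\setminus B$, we can take $w(q)\equiv w$. This settles the case $n=0$.

For $h\in\mathcal H$ and a compact set $K\subset V$, consider those $p\in U\setminus Z_h$ for which $h(p,\cdot)$ is flat at some point of $K$. They form a relatively closed subset of the open set $U\setminus Z_h$. This subset misses $A$, so it is nowhere dense. Put it into $B$, for each $h$ and each $K$ in a countable exhaustion of $V$.

Next, for each $h\in\mathcal H$, multi-index $\nu$, and index $i$, cover the set
$$\{\partial^\nu h=0,\ \partial_i\partial^\nu h\ne0\}\tag{2}$$
by countably many graphs $w_i=\psi(q,w')$. Here $w'$ denotes the other $n-1$ coordinates, and $\psi$ is admissible on an open subset of $P\times R^{n-1}$. Restricting $\mathcal H$ to one graph gives a countable set of admissible functions of $(q,w')$. Put into $B$ the meagre set that the induction hypothesis provides for each graph.

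Now let $(p,w)$ be a common zero with $p\notin B\cup Z$. Then $p\notin Z_h$ for some $h$, so $h(p,\cdot)$ vanishes at $w$ but is not flat there. Thus $(p,w)$ lies in one of the sets (2), and hence on one of the graphs. The induction hypothesis gives the required map within that graph. ∎

Let $h(p,t,x)$ be any admissible function. We claim that for $p$ outside a meagre set, and for all $(t_0,x_0)$ with $(p,t_0,x_0)$ in the domain of $h$,
$$\text{if $h(p,t_0,\cdot)$ is flat at $x_0$, then it vanishes near $x_0$.}\tag{3}$$
To see this, apply Lemma 1 to the functions $\partial_x^\nu h$, with $w=(t,x)$. We obtain a continuous map $q\mapsto(t(q),x(q))$ through $(t_0,x_0)$ such that $h(q,t(q),\cdot)$ is flat at $x(q)$. Fix a small ball $V$ about $x_0$. If $q\in A$ is near $p$, then $h(q,t(q),\cdot)$ is analytic on $V$ and flat at a point of $V$, so it vanishes on $V$. Letting $q\to p$ through $A$ proves (3).

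Now we enlarge $F$ to a countable set $\mathcal F$ of admissible functions, in any number of variables. Start with $F$ and the polynomials with rational coefficients, and repeat the following steps countably many times.

(a) Adjoin all partial derivatives, and all composites $h(p,h_1(p,w),\dots,h_j(p,w))$.

(b) For each $h$ and $i$, adjoin the function
$$(p,a,w)\mapsto\int_0^1\partial_ih(p,w_1,\dots,a+s(w_i-a),\dots,w_n)\,ds .$$

(c) For each square system $\Phi(p,w,z)=0$ of functions already present, adjoin the components of countably many implicit functions $z=\psi(p,w)$. Choose them so that their graphs cover the zeros at which $D_z\Phi$ is invertible.

In (a) and (b) the domain is the open set on which the formula makes sense. Each step preserves admissibility. Discarding a meagre set, fix a $p$ for which (3) holds for every $h\in\mathcal F$ and every division of its variables into $t$ and $x$.

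For each open set $O$ in a euclidean space, let $\mathcal C(O)$ consist of the functions that agree near each point of $O$ with some $h(p,t_0,\cdot)$. Here $h\in\mathcal F$ and $t_0$ is an arbitrary real vector.

Because $t_0$ is arbitrary, $\mathcal C(O)$ contains all real polynomials. By (a) it is an algebra, and $\mathcal C$ is closed under composition and differentiation. By (c) it is closed under local inverses and reciprocals. By (b), if a member vanishes on a hyperplane $x_i=a$, then its quotient by $x_i-a$ is a member. By (3), a member that is flat at a point vanishes nearby.

These are the hypotheses (3.1)–(3.6) of Bierstone and Milman [BM]. Their resolution theorem [BM, §5] gives the following. If $h\in\mathcal C(O)$ is not flat at $x_0$, then there is a proper smooth map $\sigma$ from a manifold onto a neighborhood of $x_0$ such that, in suitable coordinates about each point,
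$$h\circ\sigma=u(y)\,y^\nu,\qquad u(0)\neq0 .$$

Apply this to $h=F(p,t_0,\cdot)-F(p,t_0,x_0)$. (If $h$ is flat at $x_0$, then (1) is trivial.) The rest is the standard deduction [BM, §6]. Near a point of $\sigma^{-1}(x_0)$, differentiate in the variable $y_i$ of least absolute value among those with $\nu_i>0$. This gives
$$C\,|\nabla h|\circ\sigma\ \ge\ |\nabla(h\circ\sigma)|\ \ge\ c\,|h\circ\sigma|^{1-1/|\nu|}.$$
Since $\sigma$ is proper and onto, finitely many such neighborhoods yield (1). ∎

**Proof of Theorem 2.** Realize $N$ and $T$ as real analytic submanifolds of euclidean spaces, with $N\subset R^d$. This embedding is independent of the metric. Let $P$ be the space of smooth families $p=(g_t)$, which is an open subset of a separable Fréchet space. Let $A$ consist of the families that are analytic on $T\times N$. Extending a family to the ambient space and approximating it by polynomials shows that $A$ is dense.

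We carry out Simon's finite dimensional reduction [S1] with $\lambda=(p,t)$ as a parameter. Fix $\lambda_0$ and a smooth map $\varphi_0:M\to N$ that is harmonic for the corresponding metric. Use an analytic chart for $t$. Let $\Pi$ be the nearest point retraction onto $N$, which is analytic, and put $G=\Pi^*g_t$.

As $v$ ranges over the small $C^{2,1/2}$ sections of $\varphi_0^*TN\subset M\times R^d$, the maps $\varphi_v=\Pi(\varphi_0+v)$ range over a neighborhood of $\varphi_0$. With $w=\varphi_0+v$, the energy of $\varphi_v$ is
$$\mathcal E(\lambda,v)=\int_M G(w)(\nabla w,\nabla w).$$
Its gradient $\mathcal M(\lambda,v)$, for the $L^2$ product induced by $R^d$, is the projection to $\varphi_0^*TN$ of
$$-2\operatorname{div}(G(w)\nabla w)+DG(w)(\nabla w,\nabla w).$$
It differs from $\tau(\varphi_v)$ by an invertible linear map on each fiber, so the two have comparable $L^2$ norms.

Substitution into a smooth function is a smooth operation on Hölder spaces, and substitution into an analytic function is an analytic one. Thus $\mathcal E$, and $\mathcal M$ as a map into $C^{0,1/2}$, are smooth in $(t,v)$. Their derivatives are continuous in $(p,t,v)$, and they are analytic in $(t,v)$ if $p\in A$.

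The operator $L=D_v\mathcal M(\lambda_0,0)$ is elliptic and self-adjoint. Let $Q$ be the $L^2$ projection onto its finite dimensional kernel. Then $L+Q$ is an isomorphism from $C^{2,1/2}$ to $C^{0,1/2}$, and from $W^{2,2}$ to $L^2$. So for $\lambda$ near $\lambda_0$ and small $\xi\in\ker L$, the equation
$$\mathcal M(\lambda,v)+Qv=\xi$$
has a unique small solution $v=\Psi(\lambda,\xi)$. By the implicit function theorem,
$$F(p,t,\xi)=\mathcal E(\lambda,\Psi(\lambda,\xi))$$
is admissible.

For small $v_1,v_2$ we have $\mathcal M(\lambda,v_1)-\mathcal M(\lambda,v_2)=L'(v_1-v_2)$, where the coefficients of $L'$ are uniformly close to those of $L$. Hence $L'+Q$ is also an isomorphism from $W^{2,2}$ to $L^2$, with uniform bounds. Taking $v_1=v$ and $v_2=\Psi(\lambda,Qv)$, we get
$$\|v-\Psi(\lambda,Qv)\|_{W^{2,2}}\le C\|\mathcal M(\lambda,v)\|_{L^2}.$$
It follows that $\|\mathcal M\|_{L^2}\le C\|\mathcal M(\lambda,v)\|_{L^2}$ along the segment from $v$ to $\Psi(\lambda,Qv)$. Therefore
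$$|\nabla_\xi F(\lambda,Qv)|\le C\|\mathcal M(\lambda,v)\|_{L^2},\qquad
|\mathcal E(\lambda,v)-F(\lambda,Qv)|\le C\|\mathcal M(\lambda,v)\|_{L^2}^2 .\tag{4}$$

Suppose that $p$ is outside the meagre set given by Theorem 3 for $F$. Suppose also that $\varphi_{v_0}$ is harmonic for $g_t$, with $(p,t,v_0)$ near $(\lambda_0,0)$. By (4), $\mathcal E(\lambda,v_0)=F(\lambda,Qv_0)$. Combining (4) with (1) at the point $Qv_0$ gives (Ł) at $\varphi_{v_0}$.

Finally, the triples $(p,t,\varphi)$ with $\varphi$ harmonic for $g_t$ form a subset of the second countable space $P\times T\times C^\infty(M,N)$. Countably many of the neighborhoods just constructed cover this subset. Thus only a meagre set of $p$ has to be discarded. ∎

**Proof of Theorem 1.** Theorem 2, applied to each sphere, shows that $\mathcal G$ is residual and proves the statement about families. Fix $g\in\mathcal G$ and embed $(N,g)$ isometrically. We use three standard facts.

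- *Regularity* [SU, B]. If $f$ is stationary and $r^{2-m}\int_{B_r}|Df|^2$ is sufficiently small, then $f$ is smooth in $B_{r/2}$, with scale invariant bounds on all derivatives.
- *Compactness* [Lu]. A sequence of minimizing maps of bounded energy has a subsequence converging strongly in $W^{1,2}_{\rm loc}$ to a minimizing map.
- *Stratification* [S3, §3.4]. For a minimizing map, the points at which no tangent map is translation invariant along a $k$-plane form a set of dimension at most $k-1$.

A stationary map satisfies
$$\int\Big(|Df|^2\operatorname{div}X-2\sum_{i,j}D_if\cdot D_jf\;D_iX^j\Big)=0\tag{5}$$
for all smooth compactly supported vector fields $X$. If $f$ is stationary only away from $x$, then cutting off near $x$ shows that (5) still holds when $X(x)=0$. That is all we need for assertion 1.

Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi'<0$ on $[0,1)$ and $\chi=0$ on $[1,\infty)$. Put
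$$\Theta(x,r)=\int\chi(|y|^2)\,|Df_{x,r}|^2\,dy,\qquad
\delta(x,r)^2=\int_{B_8}|y\cdot Df_{x,r}|^2\,dy .$$
A radial field in (5) gives the monotonicity formula
$$r\,\partial_r\Theta(x,r)=-4\int\chi'(|y|^2)\,|y\cdot Df_{x,r}|^2\,dy .$$
Let $\Theta(x)=\lim_{r\to0}\Theta(x,r)$ and $e(x,r)=\Theta(x,r)-\Theta(x)$. Integrating the formula from $16r$ to $32r$ gives
$$\delta(x,r)^2\le C\big(e(x,32r)-e(x,16r)\big).\tag{6}$$
Since $r\,\partial_rf_{x,r}=y\cdot Df_{x,r}$, we also have
$$\|f_{x,s}-f_{x,r}\|_{L^2(B_1)}\le C\delta(x,r)\qquad(r/2\le s\le r).\tag{7}$$
Thus the tangent map at $x$ is unique whenever
$$\sum_j\delta(x,2^{-j})<\infty.\tag{8}$$

The next lemma applies (Ł) on spherical slices, an idea due to Simon [S1, S2]. Write $y=(z,w)\in R^n\times R^k$, where $n\ge3$, $k\ge0$, and $n+k=m$. For $\varphi:S^{n-1}\to N$, put $\hat\varphi(z,w)=\varphi(z/|z|)$.

**Lemma 2.** *Let $\varphi$ be a smooth harmonic map, and let $\theta=\int\chi(|y|^2)|D\hat\varphi|^2$. There are $\varepsilon>0$, $\alpha\in(0,1)$, and $C$ with the following property. If $f$ is stationary in $B_6$ (or in $B_6\setminus\{0\}$ when $k=0$) and $\|f-\hat\varphi\|_{W^{1,2}(B_6)}<\varepsilon$, then*
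$$|\Theta(0,1)-\theta|\le C\sigma^{1+\alpha},\qquad\text{where }\ \sigma^2=\int_{B_6}\big(|z\cdot D_zf|^2+|D_wf|^2\big).$$

*Proof.* Put $\rho=|z|$. If $\varepsilon$ is small, then by regularity $f$ is smooth on $\{1/2\le\rho\le3,\ |w|\le2\}$, and as close to $\hat\varphi$ there as we like in any given $C^j$ norm.

Translations and dilations preserve the harmonic map equation, so $D_wf$ and $y\cdot Df$ solve its linearization. By interior estimates, these functions have $C^1$ norm at most $C\sigma$ on $\{1\le\rho\le2,\ |w|\le1\}$. The same is then true of $z\cdot D_zf$.

On this region, the harmonic map equation says that the tension field of the slice $f^{\rho,w}(\omega)=f(\rho\omega,w)$ is the part tangent to $N$ of
$$-\rho^2f_{\rho\rho}-(n-1)\rho f_\rho-\rho^2\Delta_wf .$$
This is $O(\sigma)$, so by (Ł),
$$|E(f^{\rho,w})-E(\varphi)|\le C\sigma^{1+\alpha}.\tag{9}$$

It remains to account for the energy near the axis. Choose $b\in C_c^\infty((1,2))$ with $\int b(\rho)\rho^{n-3}d\rho=1$, and put
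$$a(w)=\int_0^\infty\chi(\rho^2+|w|^2)\rho^{n-3}d\rho,\qquad
\zeta=\chi(|y|^2)-a(w)b(\rho),\qquad
\xi(z,w)=\int_0^1s^{n-3}\zeta(sz,w)\,ds .$$
Then $\xi$ is smooth and radial in $z$, it vanishes when $\rho\ge2$ or $|w|\ge1$, and
$$(n-2)\xi+z\cdot D_z\xi=\zeta .$$
Taking $X=(\xi z,0)$ in (5) gives
$$\int\zeta|Df|^2=2\int(D\xi\cdot Df)\cdot(z\cdot D_zf)-2\int\xi|D_wf|^2 .$$
Because $D_z\xi$ is a bounded multiple of $z$, the right side is $O(\sigma^2)$. Hence
$$\Theta(0,1)=\int ab\,|Df|^2+O(\sigma^2)
=\iint a(w)b(\rho)\rho^{n-3}E(f^{\rho,w})\,d\rho\,dw+O(\sigma^2).$$
Since $\theta=E(\varphi)\int a$ and $\sigma\le C\varepsilon$, the lemma follows from (9). ∎

Now we prove assertion 1, by Simon's summation argument. Let $\hat\varphi$ be a regular tangent map at $x$ that is a strong limit, and apply Lemma 2 with $k=0$. Strong convergence gives $\Theta(x)=\theta$. Write $f_j$, $e_j$, and $\delta_j$ for $f_{x,r}$, $e(x,r)$, and $\delta(x,r)$ at $r=2^{-j}$.

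We claim that there is a $\kappa>0$ such that, for all large $j$,
$$\|f_j-\hat\varphi\|_{L^2(B_1)}\le\kappa\quad\text{implies}\quad\|f_j-\hat\varphi\|_{W^{1,2}(B_6)}<\varepsilon .$$
Indeed, suppose that a subsequence of the $f_j$ tends to $\hat\varphi$ in $L^2(B_1)$. It is bounded in $W^{1,2}(B_8)$. Since $\delta_j\to0$, its weak limits are homogeneous, and so they equal $\hat\varphi$. Moreover
$$\int\chi(|y|^2/49)|Df_j|^2=7^{m-2}\Theta(x,7\cdot2^{-j})\to7^{m-2}\theta=\int\chi(|y|^2/49)|D\hat\varphi|^2 .$$
Thus the convergence is strong on $B_6$, which proves the claim.

Let $j$ be large, and suppose that $\|f_j-\hat\varphi\|_{L^2(B_1)}\le\kappa$. Lemma 2 and (6) give
$$e_j\le C(e_{j-5}-e_j)^{(1+\alpha)/2}.$$
With $\gamma=\alpha/(1+\alpha)$, it follows that
$$\delta_j\le C(e_{j-5}-e_j)^{1/2}\le C\big(e_{j-5}^\gamma-e_j^\gamma\big).\tag{10}$$
If $e_j\le e_{j-5}/2$, the last inequality holds because $\gamma<1/2$. Otherwise it follows from
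$$(e_{j-5}-e_j)^{1/2}\ge c\,e_{j-5}^{1-\gamma}\qquad\text{and}\qquad e_{j-5}^\gamma-e_j^\gamma\ge\gamma\, e_{j-5}^{\gamma-1}(e_{j-5}-e_j).$$

Since $\hat\varphi$ is a tangent map, (7) shows that there are arbitrarily large $J$ with $\|f_J-\hat\varphi\|_{L^2(B_1)}<\kappa/2$. The right sides of (10), summed over $j\ge J$, total at most $Ce_{J-5}^\gamma$. If $J$ is large enough, then (7) and induction show that $\|f_j-\hat\varphi\|_{L^2(B_1)}\le\kappa$ for every $j\ge J$. So (10) holds for all $j\ge J$, and (8) follows. This proves assertion 1.

For assertion 2, take $n=3$ and $k=m-3$. A homogeneous minimizing map that is invariant along a $k$-plane is smooth off that plane, since otherwise its singular set would have dimension at least $m-2$. Up to rotation it is therefore $\hat\varphi$ for a smooth harmonic map $\varphi:S^2\to N$. By stratification, $f$ has such a tangent map at all points outside a set of dimension at most $k-1$.

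By (Ł), energy is locally constant on the second countable space of harmonic maps $S^2\to N$, so it takes only countably many values there. It is therefore enough to fix $\theta$ and a compact set $K\subset\Omega$, and to prove (8) off a subset of dimension at most $k-1$ of
$$S=\{x\in K:\Theta(x)=\theta\}.$$
We use a covering argument of the kind introduced in [CN, NV].

**Lemma 3.** *For each $\lambda\in(0,1)$ there are $\varepsilon>0$, $\alpha\in(0,1)$, and $C$ with the following property. Suppose that $x\in S$, $B_{40r}(x)\subset\Omega$, and*
$$e(x,32r)\le\varepsilon,\qquad\delta(x,r)\le\delta_*\le\varepsilon,\qquad e(x,r)>C\delta_*^{1+\alpha}.$$
*Then $\{x'\in B_r(x):\delta(x',r)\le\delta_*\}$ lies within distance $\lambda r$ of an affine $(k-1)$-plane.*

*Proof.* If the conclusion fails, the set contains points $x_0=x,x_1,\dots,x_k$, each at distance more than $\lambda r$ from the affine span of its predecessors. Translate, rescale, and rotate so that $x=0$, $r=1$, and these points span $\{0\}\times R^k$. Since
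$$x_i\cdot Df=y\cdot Df-(y-x_i)\cdot Df,$$
we obtain
$$\int_{B_7}\big(|z\cdot D_zf|^2+|D_wf|^2\big)\le C(\lambda)\,\delta_*^2 .\tag{11}$$

Suppose this happens with $\varepsilon=\alpha=1/i$ and $C=i$, for every $i\ge2$. The rescaled maps have bounded energy on $B_8$. By compactness and (11), a subsequence converges strongly on $B_6$ to some $\hat\varphi$, where $\varphi$ is smooth and harmonic. Also $\int\chi(|y|^2)|D\hat\varphi|^2=\theta$, because $0\le e(0,1)\le1/i$.

Lemma 2 for this $\varphi$ gives $e(0,1)\le C'\delta_*^{1+\alpha'}$ for large $i$, with $C'$ and $\alpha'>0$ fixed. This contradicts $e(0,1)>i\,\delta_*^{1+1/i}$. ∎

Fix $\lambda,\eta\in(0,1/64)$. Take $\varepsilon$, $\alpha$, and $C$ from Lemma 3, and put
$$\beta=\frac{1+\alpha}2,\qquad s=k-1+2m\eta+\frac{\log(2C_m)}{\log(1/\lambda)},$$
where $C_m\geq1$ is the dimensional covering constant that appears below. For $\mu\ge0$, let $H(\mu)$ be the statement that
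$$e(x,\lambda^j)=o(j^{-\mu})\quad\text{as }j\to\infty$$
for all $x\in S$ outside a set of dimension at most $s$. Of course $H(0)$ is true. We claim that $H(\mu)$ implies $H(\nu)$ whenever $0\le\nu<\beta(\mu+1)$. It suffices to prove this with $O(j^{-\nu})$ in place of $o(j^{-\nu})$.

For a large integer $J$, let $j_1=\lceil\eta J\rceil$ and
$$S_J=\{x\in S:\ e(x,\lambda^{j_1-1})\le\varepsilon J^{-\mu},\ \ e(x,\lambda^J)>J^{-\nu}\}.$$
A point at which $e(x,\lambda^j)$ is $o(j^{-\mu})$ but not $O(j^{-\nu})$ belongs to infinitely many $S_J$. So the claim will follow if $S_J$ can be covered by $O(\lambda^{-sJ})$ balls of radius $\lambda^J$.

If $x\in S_J$, then by (6),
$$\sum_{j\ge j_1}\delta(x,\lambda^j)^2\le C_0J^{-\mu}.$$
Put $\delta_*^2=C_0\eta^{-1}J^{-\mu-1}$. Call an index $j\in[j_1,J)$ *good* for $x$ if $\delta(x,\lambda^j)\le\delta_*$. At most $\eta J$ indices in this range fail to be good. For large $J$ we have $\delta_*\le\varepsilon$ and $C\delta_*^{1+\alpha}<J^{-\nu}$, because $\nu<\beta(\mu+1)$. Since $e(x,r)$ is monotone in $r$, Lemma 3 applies at $x$ with $r=\lambda^j$ for every good $j$.

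Divide $S_J$ into at most $2^J$ classes according to the set of good indices. Let $Y$ be one class and let $x\in Y$.

If $j$ is good, then Lemma 3 shows that $Y\cap B_{\lambda^j}(x)$ can be covered by $C_m\lambda^{-(k-1)}$ balls of radius $\lambda^{j+1}$ centered in $Y$. For the other indices $j\in[0,J)$, of which there are at most $2\eta J+1$, it can be covered by $C_m\lambda^{-m}$ such balls.

Start with a bounded number of unit balls, refine $J$ times, and add over the classes. This covers $S_J$ by at most a constant times
$$(2C_m)^J\,\lambda^{-(k-1)J-m(2\eta J+1)}=\lambda^{-m}\lambda^{-sJ}$$
balls of radius $\lambda^J$. The claim is proved.

The iterates of $\mu\mapsto\beta(\mu+1)$ converge to $\beta/(1-\beta)>1$. So finitely many applications of the claim give $H(\mu)$ for some $\mu>1$. At a point where $e(x,\lambda^j)=o(j^{-\mu})$, (6) and the Cauchy–Schwarz inequality give
$$\sum_{2^l\le j<2^{l+1}}\delta(x,2^{-j})=O\big(2^{l(1-\mu)/2}\big),$$
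and hence (8). Thus the subset of $S$ on which (8) fails has dimension at most $s$. Letting $\lambda$ and $\eta$ tend to $0$ makes $s$ tend to $k-1=m-4$. This proves Theorem 1. ∎

## Remarks

The degenerate harmonic maps covered by Theorem 2 cannot be perturbed away. Give $S^2\times S^1$ a metric equal to $(1-s^2/4)g_{S^2}+ds^2$ near $s=0$. Then $S^2\times\{0\}$ is a nondegenerate minimal sphere. The rational maps $\psi$ of degree two onto it form a connected 10-dimensional family of harmonic maps.

The tangential second variation at $\psi$ is nonnegative, with nullity 10. The normal second variation is $\int|\nabla u|^2-\frac12u^2$, computed in the metric pulled back by $\psi$. For $\psi_0(z)=z^2$, the first two eigenvalues of the laplacian of that metric are $0$ and $3/4$, so the index is 1 and the nullity is 10. For $\psi_1(z)=z+\epsilon/z$ with $\epsilon$ small, logarithmic cutoff functions on the two sheets show that the index is at least 2.

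For every nearby metric the minimal sphere persists, and so does its family of double covers. By semicontinuity, the index is still at most 1 at $\psi_0$ and at least 2 at $\psi_1$. But the index is locally constant along a Morse–Bott critical manifold. So for every nearby metric, energy fails to be Morse–Bott at some harmonic sphere.

If one bounds the maps, "residual" in Theorem 2 improves to "open and dense". Fix $M$ and $\Lambda$. Let $\mathcal G_l$ be the set of metrics for which there are $c_1,\dots,c_l\in[0,l]$ with
$$\min_i|E(\psi)-c_i|\le l\,\|\tau(\psi)\|_{L^2}^{1+1/l}$$
for all smooth $\psi$ of $C^3$ norm at most $\Lambda$, measured in a fixed embedding of $N$. Each $\mathcal G_l$ is closed. By the Arzelà–Ascoli theorem, each metric with property (Ł) lies in some $\mathcal G_l$. By Baire's theorem, the interiors of the $\mathcal G_l$ therefore have dense union. It follows that the metrics admitting examples like White's, with a tangent map of $C^3$ norm less than $\Lambda$ on the unit sphere, form a nowhere dense set.

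Theorem 2 used the space of all metrics only through the density of the analytic ones. So the results also hold within smaller classes, such as the conformal class of an analytic metric. Another such class consists of the warped products $dx^2+dy^2+(2-V(x,y))g_{S^2}$ on $T^2\times S^2$, which are compact versions of the targets in [W1]. A generic choice of the potential $V$ alone restores uniqueness for regular tangent maps.

Suppose that $g\in\mathcal G$ admits no nonconstant minimizing tangent maps from $R^j$ for $j<n$. Then singular sets have dimension at most $m-n$ [SU]. The proof above, with $k=m-n$, gives uniqueness everywhere if $m=n$, and off a set of dimension at most $m-n-1$ if $m>n$.

## Open questions

**1.** For generic metrics, is the exceptional set in Theorem 1 empty? The first case is $m=4$, with a tangent map that is singular along finitely many rays.

**2.** Do the metrics without property (Ł) have measure zero in a suitable sense? The proof of Lemma 1 uses Baire category in an essential way.

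**3.** Can a minimal variety have more than one tangent cone at a point [W1, Question 3]? Tangent cones are minimal for the euclidean metric whatever the ambient metric may be, so the method of this paper has no parameter to vary.
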